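\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\renewcommand{\paragraph}[1]{\smallskip\noindent\textbf{#1}.}

\title{Kinetic Minimum Spanning Trees and\\ Trajectory Grouping at All Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Which moving entities form a group depends on a distance threshold, and the groups for all thresholds are determined by the minimum spanning tree of the entities. We show how to maintain such a tree in almost optimal time. More generally, let the edge weights of an arbitrary graph with at most $m$ edges vary over time, such that any two edges change order a bounded number of times. For every $\eta>0$ we give a deterministic kinetic data structure that maintains the exact minimum spanning tree in $O((m+U+K)m^{\eta})$ total time, where $U$ is the number of edge insertions and deletions and $K$ is the number of changes to the tree. The best previous bound for general graphs on $n$ vertices, due to Agarwal, Eppstein, Guibas, and Henzinger (1998), is roughly $n^{2/3}$ per change and requires linear weights. As a consequence, the parametric minimum spanning tree problem can be solved in $O(mn^{1/3+\eta})$ time instead of $O(mn\log n)$. For $n$ entities with trajectories of $\tau$ edges, in any fixed dimension, we compute the Euclidean minimum spanning tree at all times in $O((\tau n^2+K)n^\eta)$ time. After that, the Reeb graph of the trajectory grouping structure for any threshold, with its components, can be reported in time nearly linear in its size.
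\end{abstract}

\section{Introduction}

A basic question about trajectory data is which entities travel together, and how this changes over time. Buchin, Buchin, van Kreveld, Speckmann, and Staals~\cite{grouping} answered it with the \emph{trajectory grouping structure}. They place a disc of radius $\eps$ around every entity and record the merges and splits of the union of the discs in a Reeb graph, from which they derive the maximal groups. For $n$ trajectories of $\tau$ edges, their algorithm builds this graph in $O(\tau n^2\log n)$ time.

The structure is meant to be viewed at several scales. Its size and duration parameters only filter the groups, but a new value of $\eps$ changes the Reeb graph itself. A suitable value is often not known in advance. Van Goethem et al.~\cite{goethem} therefore precompute the maximal groups for all values of $\eps$; their bound for this is $O(\tau n^4\log^2 n)$ already for entities on a line. A more compact object also holds the information for all scales: the minimum spanning tree (MST) of the entities, followed through time. The obstacle is to compute it without spending much more time than it takes to write down its changes.

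This is the \emph{kinetic MST problem}, which has been studied mostly for its own sake. Consider a graph with $n$ vertices and $m$ edges whose weights are linear functions of time. This \emph{parametric} case goes back to Gusfield~\cite{gusfield}. The tree changes $O(mn^{1/3})$ times~\cite{dey}, and it can change $\Omega(m\log n)$ times~\cite{eppstein21}. Fern\'andez-Baca, Slutzki, and Eppstein~\cite{fse} compute all trees in $O(mn\log n)$ time. Agarwal, Eppstein, Guibas, and Henzinger~\cite{aegh} spend $O(n^{2/3}\log^{4/3}n)$ time per change, also when edges are inserted and deleted, and have smaller polynomial bounds for minor-closed families. To our knowledge these are still the best bounds for general graphs; see also~\cite{eppstein21}. Distances between moving points are not linear in time. For points in the plane, the data structure of Rahmati et al.~\cite{rahmati} may process a near-cubic number of events, and its running time is not bounded in terms of the number of changes to the tree.

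For \emph{fixed} weights, an MST can be maintained in polylogarithmic time per edge update~\cite{hlt,mpy}. Such structures rely on the relative order of the edges. With moving weights this order may change $\Theta(m^2)$ times while the tree stays the same.

\paragraph{Contributions} We maintain the MST of an arbitrary graph, with nonlinear weights and under edge updates, in $O(m^\eta)$ amortized time per change, for every $\eta>0$. Every algorithm has to read the input and report the changes, so this is optimal on every instance up to the factor $m^\eta$.

The algorithm rests on two observations. Firstly, we can certify a non-tree edge by \emph{any} cycle on which it is the heaviest edge. If a tree edge becomes the heaviest edge of that cycle, then the MST really changes. So only comparisons between two non-tree edges can raise false alarms. Secondly, once small pieces of the tree are contracted, these comparisons can be planned ahead. For any constant $\kappa$ we can divide the future into $O(\kappa)$ phases, in each of which all but a $1/\kappa$ fraction of the edges are certified by short cycles. The constant hidden in $O(\kappa)$ does not depend on $\kappa$. Recursing on the uncertified edges therefore loses a fixed factor on each of only $\log_\kappa m$ levels.

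The schedule of phases is the main new ingredient, and several others are borrowed. Contracting the stable part of the tree and rebuilding periodically is common in dynamic MST algorithms~\cite{frederickson,eppstein94,hlt}. Chen et al.~\cite{chen} use a hierarchy of sparsifiers in which discarded edges are embedded along short paths with low congestion. We also use short cycle decompositions~\cite{chu,lsy}, top trees~\cite{toptrees}, and kinetic tournaments~\cite{bgh}.

\paragraph{A Model for Changing Weights} A \emph{kinetic graph} has $n$ vertices and at most $m\ge n$ edges at any time. Parallel edges are allowed. Every edge has a weight function. At time $t$ we order the edges by their weights just after $t$, and we break remaining ties by a fixed numbering. This order defines a unique minimum spanning forest. We assume that the order of any two edges changes at most $s$ times, for a constant $s\ge1$, and is constant on the half-open intervals $[a,b)$ between these changes. As usual for kinetic data structures, we assume that the order of two given edges and the times at which it changes can be found in $O(1)$ time, and that times can be compared in $O(1)$ time. Polynomials of degree at most $s$ are the standard example. No general position is needed.

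An \emph{update} inserts or deletes an edge at the current time, without advance notice. A change of weight function is a deletion and an insertion. We write $U$ for the number of updates, and $K$ for the number of times that an edge enters or leaves the minimum spanning forest.

\paragraph{Results and Organization} In Section~\ref{sec:represent} we show how to recover the grouping structure for any $\eps$ from the moving MST. In Section~\ref{sec:cycles} we construct the schedules. Section~\ref{sec:compute} contains our main result, Theorem~\ref{thm:main}: the minimum spanning forest of a kinetic graph can be maintained deterministically in $O((m+U+K)m^\eta)$ time and $O(m^{1+\eta})$ space. In Section~\ref{sec:consequences} we apply it to parametric spanning trees and to moving entities.

\section{Representing the Grouping Structure at All Scales}
\label{sec:represent}

Let $\X$ be a set of $n$ entities in the plane, or in a space of any higher fixed dimension. Each follows a polygonal trajectory with vertices at the times $t_0,\dots,t_\tau$. We use the definitions of~\cite{grouping}. The \emph{components} at time $t$ are the connected components of the graph that joins entities at distance at most $2\eps$. The Reeb graph $\RR_\eps$ has a vertex for each component at $t_0$ and at $t_\tau$, and for each merge and split. Each of its edges $e$ carries the component $C_e$ that exists between its two vertices. A set of entities is a \emph{group} during a time interval if it lies within one component throughout. The group is \emph{maximal} if neither the set nor the interval can be enlarged. Groups that are too small or too brief can be discarded afterwards.

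\subsection{The Moving Spanning Tree}

Let $T(t)$ be the Euclidean MST of $\X$ at time $t$, and let $K$ count its changes. By the cycle property of MSTs, the components at time $t$ are the trees that remain after removing all edges longer than $2\eps$ from $T(t)$. An \emph{arc} is a pair of entities together with a maximal interval, inside one time step, during which the pair is an edge of $T(t)$. There are $O(\tau n+K)$ arcs, and the squared length of an arc is a convex quadratic function of time. The following lower bound is known (see~\cite{kti}); we include it for comparison with our running time.

\begin{lemma}\label{lem:lower}
There are inputs with $K=\Omega(\tau n^2)$.
\end{lemma}
\begin{proof}
In the construction of~\cite[Lemma~1]{grouping}, $\Omega(n^2)$ different pairs of entities meet during every other time step, each pair at a point where no third entity is present. A pair that meets is an edge of the MST at that time, and only $n-1$ pairs are edges at the start of the step.
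\end{proof}

\subsection{Recovering the Reeb Graph}

Let $\Lambda_\eps=\sum_e|C_e|$ be the size of $\RR_\eps$ with its components written out. As in~\cite{grouping}, we assume that a query value $\eps$ is nondegenerate. Here this means that at any time at most one pair is at distance exactly $2\eps$, that its distance then passes through $2\eps$, and that no arc begins or ends at such a time.

\begin{theorem}\label{thm:query}
Given the arcs, we can build a data structure of size $O(\tau n+K)$ in $O((\tau n+K)\log(\tau n))$ time that, for a query value $\eps$, reports $\RR_\eps$ and its components in $O(\Lambda_\eps\log(\tau n))$ time. The maximal groups can then be listed in $O(\Lambda_\eps+N_{\rm out})$ time, where $N_{\rm out}$ is their total size.
\end{theorem}
\begin{proof}
Components can change only when some pair $xy$ is at distance $2\eps$. The tree is constant around that time, so they change if and only if $xy$ is a tree edge. Thus the merge and split vertices are exactly the moments at which the length of an arc crosses $2\eps$. We cut each arc into at most two parts of monotone length and store their length ranges in an interval tree. One stabbing query finds these vertices, and we sort them by time.

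For each entity we also store the time intervals of its arcs in an interval tree. This lets us search $T(t)$ for any $t$. Two MST edges of positive length at a common vertex form an angle of at least $60^\circ$, so each entity has $O(1)$ tree edges longer than $2\eps$. Hence we can enumerate a component $C$ in $O(|C|\log(\tau n))$ time. We do so at $t_0$, and for the outgoing edges of every merge and split vertex. Each entity remembers its current edge of $\RR_\eps$, which tells us the incoming edges of the next vertex.

Finally, the algorithm of~\cite[Section~3.2]{grouping} lists the maximal groups. Apart from the output, it spends time linear in the number of entities involved at each vertex.
\end{proof}

The component created at a start or merge vertex is a maximal group that begins there. The component destroyed at a split vertex is a maximal group that ends there. So $\Lambda_\eps\le 2N_{\rm out}$ if no groups are discarded, and the whole query then takes time nearly linear in its output. It remains to compute the arcs.

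\section{Certifying Edges with Short Cycles}
\label{sec:cycles}

In this section there are no updates and no spanning tree. We fix an integer $d\ge1$ and let
\[
\ell=2^d,\qquad L=s\ell^2 .
\]
Loops and pairs of parallel edges count as cycles. A \emph{trail} is a walk without repeated edges.

\subsection{Finding Short Cycles}

We need a short cycle decomposition~\cite{chu,lsy} with cycles of constant length, and we can afford to leave many edges unused. For this a simple construction suffices. It adapts the pairing technique of Blum, Kalai, and Wasserman~\cite{bkw}.

\begin{lemma}\label{lem:cycles}
In a multigraph with $N$ vertices and $x\ge N$ edges we can find, in $O(x\log x)$ time, edge-disjoint simple cycles of length at most $\ell$ that together contain all but at most $2\ell N^{1+1/d}$ edges.
\end{lemma}
\begin{proof}
Name the vertices by distinct strings of $d$ digits in base $q=\lceil N^{1/d}\rceil$. After round $i$ we have edge-disjoint directed trails of $2^i$ edges, each with two ends that agree in their first $i$ digits. For $i=0$ these are the edges, directed arbitrarily.

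In round $i+1$ we sort the trails into classes by their first vertex and by digit $i+1$ of their last vertex. We pair up the trails in each class and discard at most one per class. Two paired trails, from $u$ to $v$ and from $u$ to $v'$, combine into a trail from $v$ to $v'$. These two vertices agree with $u$ in the first $i$ digits, and with each other in digit $i+1$.

After $d$ rounds all trails are closed, and we split them into simple cycles. We discarded at most $Nq\sum_{i<d}2^i\le2\ell N^{1+1/d}$ edges.
\end{proof}

\subsection{Scheduling the Cycles}

Let $\Gamma$ be a multigraph whose edge set $X$ has weight functions as in our model. A \emph{witness} is a triple $(f,Z,J)$, where $Z$ is a simple cycle of length at most $\ell$ and $f$ is the heaviest edge of $Z$ throughout the time interval $J$. We say that $f$ \emph{owns} the witness. A \emph{schedule} from time $t$ consists of a set of witnesses, a partition of $[t,\infty)$ into half-open \emph{phases}, and a set $Y\subseteq X$ of \emph{exposed} edges for each phase. We require that at every time in a phase, every edge of $X\setminus Y$ owns a witness whose interval contains that time.

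\begin{lemma}\label{lem:schedule}
For every integer $\kappa\ge2$ there is a constant $Q=Q(s,d,\kappa)$ with the following property. If $\Gamma$ has $N$ vertices and $x\ge QN^{1+1/d}$ edges, then in $O(x\log x)$ time we can compute a schedule such that (i) there are at most $7L\kappa$ phases, (ii) at most $x/(2\kappa)$ edges are exposed in each phase, and (iii) every edge lies on the cycles of at most $Q$ witnesses.
\end{lemma}
\begin{proof}
Let $y=x/(6\kappa)$, $g=\lceil4\ell\ln(6\kappa)\rceil$, and $B=(2L)^g$. We take $Q\ge24\kappa\ell\,2^B$, so that $2\ell N^{1+1/d}\le y/2^{B+1}$. By Lemma~\ref{lem:cycles}, every set $F$ of at least $y/2^B$ edges then yields at least $|F|/(2\ell)$ edge-disjoint short cycles.

The heaviest edge of a short cycle changes at most $s\binom{\ell}{2}<L$ times. We call the cycle \emph{steady} on an interval $[a,b)$ if none of these change times lies in $(a,b)$. A steady cycle gives a witness for its heaviest edge.

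We maintain a partition of $[t,\infty)$ into half-open \emph{slots}. An edge is \emph{open} in a slot if it does not yet own a witness whose interval contains the slot. Initially there is one slot, in which all edges are open. We proceed in three stages.

\emph{Stage 1: few open edges in every slot.} Suppose the set $F$ of open edges in some slot has size more than $y$. We find $z\ge|F|/(2\ell)$ edge-disjoint short cycles in $F$. Together they have fewer than $zL$ change times in the slot, counted with multiplicity. We scan these from left to right, and cut the slot at a change time whenever the count since the previous cut would exceed $z/2$. Each cut uses up more than $z/2$ change times, so we get at most $2L$ new slots. In each of them at least $z/2$ cycles are steady, and we record their witnesses. The owners are distinct, so each new slot has at most $(1-\frac1{4\ell})|F|$ open edges.

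Since $(1-\frac1{4\ell})^g\le\frac1{6\kappa}$, this process ends after at most $g$ generations. We then have at most $B$ slots, each with at most $y$ open edges. The slots do not change any more.

\emph{Stage 2: few open slots for most edges.} Call an edge \emph{persistent} if it is open in at least $L$ slots. Suppose more than $y$ edges are persistent. Then at least $y/2^B$ of them are open in exactly the same slots, and among these we find at least $y/(2^{B+1}\ell)$ edge-disjoint short cycles. Each cycle has fewer than $L$ change times, so it is steady in one of the slots in which all its edges are open. We record that witness, which closes its owner in that slot.

After Stage~1 there are at most $By$ pairs of an edge and a slot in which it is open. Each round closes at least $y/(2^{B+1}\ell)$ of them. So after at most $2^{B+1}\ell B$ rounds, at most $y$ edges are persistent.

\emph{Stage 3: merging slots into phases.} Let the \emph{load} of a slot be the number of non-persistent edges that are open in it. Every load is at most $y$, and the loads sum to at most $Lx$. We merge consecutive slots from left to right, and end a phase as soon as its total load reaches $y$. This gives at most $Lx/y+1\le7L\kappa$ phases, each of load less than $2y$. In a phase we expose all persistent edges and all edges that are open in one of its slots. These are at most $3y=x/(2\kappa)$ edges. This proves (i) and (ii).

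The number of applications of Lemma~\ref{lem:cycles} is bounded in terms of $s$, $d$, and $\kappa$. Each adds at most $2L$ witnesses through any one edge. This gives the running time, and also (iii) if $Q$ is large enough.
\end{proof}

The number of slots is a huge function of $\kappa$. What matters is that the number of phases is only linear in $\kappa$.

\section{Computing the Spanning Tree}
\label{sec:compute}

We first make the graph connected by adding a fixed spanning path of dummy edges. They are heavier than all real edges and have a fixed order. The set of dummy edges in the MST depends only on the connected components of the real graph, and an update changes it by at most one edge. So $D=m+U+K$ grows by at most a constant factor, and from now on all quantities refer to the enlarged graph.

Given $\eta>0$, we let $\gamma=\eta/5$ and $d=\lceil1/\gamma\rceil$. This fixes $\ell$ and $L$. We then choose an integer $\kappa\ge2$ with $7L\le\kappa^\gamma$, and take $Q$ from Lemma~\ref{lem:schedule}. All of these are constants.

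\subsection{Storing the Tree}

We store the current tree $T$, which may briefly be a forest, using top trees. A \emph{cluster} is a connected set of edges of $T$ with at most two \emph{boundary vertices}, that is, vertices that are also incident to an edge of $T$ outside the set. A top tree is a binary tree of clusters. Its leaves are the single edges, and every other cluster is the union of its two children. Alstrup et al.~\cite{toptrees} deterministically maintain top trees of height $O(\log n)$ in linear space. Linking or cutting an edge takes $O(\log n)$ time, and destroys and creates $O(\log n)$ clusters. A surviving cluster keeps its edges, boundary vertices, and children.

A \emph{segment} is a leaf or a cluster with two boundary vertices. Its \emph{path} is the edge itself or the path between the boundary vertices, respectively. The path of a non-leaf segment is either the path of one child, or the concatenation of the paths of both children. The \emph{top} of a segment is the currently heaviest edge on its path.

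A \emph{tree item} is a segment together with a maximal period during which it exists and has the same top. A \emph{non-tree item} is an edge together with a maximal period during which it is present and not in $T$. So every item stands for one fixed edge. An item is \emph{born} and \emph{dies} at the two ends of its period.

\begin{lemma}\label{lem:items}
If $T$ undergoes $O(D)$ links and cuts, then there are $O(Dm^\gamma)$ items. The tops can be maintained in $O(\log n)$ time per item.
\end{lemma}
\begin{proof}
There are $O(D)$ non-tree items. We maintain the tops as in a kinetic tournament. A segment formed by concatenating two paths keeps, in a priority queue, the next time at which the tops of its children change order. Changes are propagated bottom-up. This costs $O(\log n)$ time per tree item.

Let $A=O(D\log n)$ be the number of clusters ever created. Fix an integer $b$, and let $I_i$ be the number of items of segments of height at most $ib$. Then $I_0\le A$. Consider a segment $\sigma$ with height in $(ib,(i+1)b]$. Its path consists of the paths of at most $2^b$ descendant segments of height at most $ib$, and these stay the same while $\sigma$ exists. Let $x_\sigma$ be the number of their items that are born during the life of $\sigma$.

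We cut the life of $\sigma$ into at most $x_\sigma/2^b+1$ windows, each with at most $2^b$ of these births in its interior. At most $2^{b+1}$ items of the descendants occur in one window. Each is an edge restricted to an interval, so the successive heaviest ones form a Davenport--Schinzel sequence of order $s+2$. Hence $\sigma$ has at most $\lambda(x_\sigma/2^b+1)$ items, where $\lambda=\lambda_{s+2}(2^{b+1})$ is the maximum length of such a sequence. A birth is counted in $x_\sigma$ for at most $b$ ancestors $\sigma$ in this range of heights. Therefore
\[
I_{i+1}\le(1+b\lambda2^{-b})\,I_i+\lambda A .
\]
Since $\lambda_{s+2}(q)=q^{1+o(1)}$~\cite{sa}, the factor $1+b\lambda2^{-b}$ is $2^{o(b)}$. The recurrence is applied $O(1+(\log n)/b)$ times. For a large enough constant $b$ we get $O(An^{\gamma/2})=O(Dm^\gamma)$ tree items.
\end{proof}

\begin{lemma}\label{lem:skeleton}
Let $P$ be a set of non-tree edges. In $O(|P|\log n)$ time we can find $O(|P|\log n)$ segments with edge-disjoint paths, such that every path in $T$ between two endpoints of edges of $P$ is a concatenation of some of these paths. Replacing each segment by one edge gives a forest $S(P)$, which is connected if $T$ is. Furthermore, we can find the edges in which $T$ differs from the minimum spanning forest of $T\cup P$ in $O(|P|\log^2m)$ time.
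\end{lemma}
\begin{proof}
At each endpoint that is not isolated in $T$ we mark one incident edge of $T$. We then split all proper ancestors of the marked leaves. This partitions the trees concerned into $O(|P|\log n)$ clusters, which meet only in boundary vertices. A non-leaf cluster in this partition contains no marked edge, so it can contain an endpoint only as a boundary vertex. Hence a path between endpoints that enters it runs from one boundary vertex to the other. We keep the paths of the segments in the partition. This removes only pendant subtrees of $T$, which proves the claims about $S(P)$.

Every cycle of $T\cup P$ consists of edges of $P$ and whole paths of segments. Its heaviest edge is therefore in $P$ or is the top of a segment. So it suffices to run Kruskal's algorithm on $S(P)\cup P$, with each segment weighted by its top.
\end{proof}

We call $S(P)$ the \emph{skeleton} of $P$.

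\subsection{Storing the Non-Tree Edges}

The non-tree edges are certified by a sequence of \emph{levels}. We first describe a single level.

\paragraph{Building a Level} We are given a set $X$ of non-tree items at a time $t$ at which $T$ is the MST. We compute $S(X)$, and for each of the two ends of each edge of $X$ we attach a new pendant edge, a \emph{stub}, at that vertex. The resulting tree has at most $c|X|\log m$ edges, for a constant $c$. Let
\[
\rho=\lceil Qc\,m^{1/d}\log m\rceil .
\]
If the tree has at most $3\rho$ edges, it forms a single \emph{piece}. Otherwise we partition its edges into connected pieces of between $\rho$ and $3\rho$ edges. This is done bottom-up, by cutting off a piece whenever $\rho$ edges have accumulated below a vertex and adding the last remainder to an adjacent piece. Different pieces may share a vertex.

Let $\Gamma$ be the multigraph that has the pieces as vertices, and in which each $f\in X$ joins the pieces that contain its stubs. If there is only one piece, then all edges are loops. We use each loop as its own witness, with one phase and no exposed edges. Otherwise the number $N$ of pieces satisfies $N\le|X|/(Qm^{1/d})$. Since $N\le m$, we get $|X|\ge QN^{1+1/d}$, and we compute a schedule from time $t$ using Lemma~\ref{lem:schedule}.

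Next we \emph{lift} each witness $(f,Z,J)$. In every piece that $Z$ visits, we connect the two relevant stubs by the path inside that piece. The lift consists of the non-tree items of $Z$ and the $O(\rho)$ current tree items of the segments on these paths. The cycle $Z$ is simple and the pieces are edge-disjoint, so the lift describes a closed trail in the original graph. A piece has at most $3\rho$ stubs, so by Lemma~\ref{lem:schedule}(iii),
\begin{equation}\label{eq:congestion}
\text{every item lies on at most $3\rho Q$ lifts of the level.}
\end{equation}
With each item we store these lifts.

The \emph{alarm time} of the witness is the first time in $J$, if any, at which the edge of a tree item on its lift is heavier than $f$. All these edges are fixed, so we can compute the alarm time right away. The alarm time of $f$ is the earliest one among its witnesses, and we put it in the priority queue. Building the level takes $O(|X|\rho\log m)$ time and $O(|X|\rho)$ space.

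\begin{lemma}\label{lem:alarm}
Let $(f,Z,J)$ be a witness, and suppose that all items on its lift are alive at a time $t'\in J$. If $t'$ is before its alarm time, then $f$ is not in the MST at $t'$. If $t'$ is its alarm time, then the edge of some tree item on the lift is not in the MST at $t'$.
\end{lemma}
\begin{proof}
The heaviest edge of a closed trail is the heaviest edge of a cycle, so it is not in the MST. By the definition of a witness, $f$ is the heaviest non-tree edge on the trail. The heaviest tree edge on the trail is the edge of one of its tree items. The alarm time is the first time in $J$ at which the latter is the heavier of the two.
\end{proof}

In particular, all alarm times are later than the time $t$ of the build, because $T$ is the MST at $t$.

\paragraph{The Hierarchy} An edge $f\in X$ becomes \emph{spoiled} for a level when its alarm time is reached, or when an item on one of its lifts dies. This includes the death of $f$ itself. The edge remains spoiled as long as the level exists, and its alarm is cancelled. The level \emph{covers} the edges of $X$ that are neither spoiled nor exposed in its current phase.

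Let $m_i=m/\kappa^i$ and $h=\lfloor\log_\kappa m\rfloor+1$, so that $m_h<1\le m_{h-1}$. We keep levels $0,\dots,h-1$ and sets $E_0\supseteq E_1\supseteq\dots\supseteq E_h$. Here $E_0$ contains all living non-tree items, and $E_{i+1}$ contains the items of $E_i$ that level $i$ does not cover. Level $i$ is always built with $X$ equal to the current set $E_i$.

The sets are stored explicitly. A newborn non-tree item joins all of them, and a dead one leaves all of them. A living edge that is spoiled while level $i$ covers it joins $E_{i+1},\dots,E_h$. Between events we maintain the following invariant:
\begin{equation}\label{eq:invariant}
T\text{ is the MST, and }|E_i|\le m_i\text{ for }0\le i\le h.
\end{equation}
In particular $E_h$ is empty, so every non-tree edge is covered by some level.

\subsection{Handling Events}

We initialize by computing the MST and building the levels in order. An \emph{event} is a time $t$ at which an update occurs, a top changes, an alarm time is reached, or a phase ends. We handle everything that happens at time $t$ together, in three steps. Whenever an item dies, we immediately spoil the edges that depend on it.

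\begin{enumerate}
\item Bring the tops up to date and perform the updates. An inserted edge is born as a non-tree item, and a deleted tree edge is cut from $T$. Then spoil the still unspoiled edges whose alarm time is $t$.
\item If a phase ends at $t$, let $j$ be the first level at which this happens. Move level $j$ to its next phase, recompute $E_{j+1}$ from $E_j$, discard all later levels, and let $P=E_{j+1}$. If no phase ends, let $P=E_h$. Find the MST of $T\cup P$ with Lemma~\ref{lem:skeleton}. Turn $T$ into this tree by cutting and linking only the edges in which they differ.
\item For $i=0,\dots,h-1$ in this order: if level $i$ has been discarded, or if $|E_{i+1}|>m_{i+1}$, then discard all remaining levels from $i$ onwards and build level $i$ from $E_i$.
\end{enumerate}

\begin{lemma}\label{lem:correct}
The algorithm maintains invariant~\eqref{eq:invariant}.
\end{lemma}
\begin{proof}
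A covered edge owns a witness for the current time. All items on the lift of this witness are alive, and its alarm time has not been reached. By Lemma~\ref{lem:alarm}, a covered edge is not in the MST. Between events all non-tree edges are covered, so $T$ remains the MST. In Step~2, every non-tree edge outside $P$ is covered at time $t$. So the MST at time $t$ is contained in $T\cup P$, and Step~2 finds it.

For the sizes we use induction on $i$ in Step~3, starting from $|E_0|\le m$. If level $i$ is not rebuilt, then $|E_{i+1}|\le m_{i+1}$ by the test. If it is rebuilt, then $E_{i+1}$ is the exposed set of its first phase. Its size is at most $|E_i|/(2\kappa)\le m_{i+1}/2$.
\end{proof}

\paragraph{Analysis} By Lemma~\ref{lem:correct}, every link and cut is a true change of the MST. So there are $O(D)$ of them, and Lemma~\ref{lem:items} bounds the number of items by $O(Dm^\gamma)$. This bound does not depend on what happens in the levels.

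Let $M$ be the total number of spoilings and births of non-tree items. We charge every spoiling to the death of an item on a lift of the spoiled edge. For a spoiling caused by an alarm, Lemma~\ref{lem:alarm} gives a tree item on the lift whose edge is not in the MST. Step~2 of the same event cuts that edge, so the item dies and can take the charge. By~\eqref{eq:congestion}, an item is charged at most $3\rho Q$ times for each of the $h$ levels. Hence
\[
M=O(\rho h\,Dm^\gamma).
\]

\begin{lemma}\label{lem:rebuilds}
If level $i$ is built $r_i$ times, then $r_im_i=O((m+M)m^\gamma)$.
\end{lemma}
\begin{proof}
We say that level $i$ \emph{overflows} if Step~3 rebuilds it because $|E_{i+1}|>m_{i+1}$, although it had not been discarded. At most $m_{i+1}/2$ edges of $E_{i+1}$ are then exposed in its current phase. Each other edge of $E_{i+1}$ was spoiled for level $i$, or joined $E_i$ after level $i$ was built. No earlier level has been rebuilt or has changed phase since that build. So an edge can have joined $E_i$ only by a birth or a spoiling. Thus more than $m_{i+1}/2$ births and spoilings took place since the build, and level $i$ overflows at most $2M/m_{i+1}$ times in total.

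Every other build of a level $i\ge1$ coincides with the start of a phase of level $i-1$, possibly its first phase. A schedule has at most $7L\kappa$ phases, so
\[
r_0\le1+2M/m_1,\qquad r_i\le7L\kappa\,r_{i-1}+2M/m_{i+1}.
\]
Multiplying by $m_i$ cancels the factor $\kappa$ in the first term:
\[
r_0m_0\le m+2\kappa M,\qquad r_im_i\le7L\,r_{i-1}m_{i-1}+2\kappa M .
\]
It follows that $r_im_i\le2(7L)^i(m+2\kappa M)$. Finally, $(7L)^i\le\kappa^{\gamma i}\le m^\gamma$ for $i\le h-1$.
\end{proof}

We now add up the costs. One build of level $i$ takes $O(m_i\rho\log m)$ time. This also pays for discarding the level, and for scanning the list of lifts of each of its items once. Each birth or spoiling costs $O(h\log m)$ time for updating the sets and the queue.

Consider Step~2. If no phase ends, then $P$ contains only edges that were born or spoiled in this event, because $E_h$ was empty before. If a phase of level $j$ ends, then $E_j\supseteq P$ contains at most $m_j$ further edges. So Step~2 costs $O(\log^2m)$ per birth or spoiling, and $O(m_j\log^2m)$ for each of the $O(1)$ phases per build of level $j$. The remaining overhead is $O(h)$ per event, and every event involves an update, a new item, a spoiling, or the end of a phase.

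By Lemma~\ref{lem:rebuilds}, and since $\rho=O(m^\gamma\log m)$ and $h=O(\log m)$, the total time is
\[
(m+M)\,m^\gamma\rho\,\log^{O(1)}m\;=\;D\,m^{4\gamma}\log^{O(1)}m\;=\;O(Dm^\eta).
\]
The space is $O(mh+\sum_im_i\rho)=O(m^{1+\eta})$. We conclude:

\begin{theorem}\label{thm:main}
Fix $s\ge1$ and $\eta>0$. Given a kinetic graph with at most $m$ edges at any time, in which any two edges change order at most $s$ times, we can deterministically maintain the minimum spanning forest using $O(m^{1+\eta})$ space. The total running time up to any moment is $O((m+U+K)m^\eta)$, where $U$ and $K$ are the numbers of updates and of changes to the forest up to that moment.
\end{theorem}

\section{Consequences}
\label{sec:consequences}

\paragraph{Parametric Spanning Trees} For linear weights we start at $t=-\infty$, where the edges are ordered by slope, and perform no updates. In a simple graph we have $m\le n^2$, and Dey~\cite{dey} proved that $K=O(mn^{1/3})$. Applying Theorem~\ref{thm:main} with $\eta/2$ gives the following.

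\begin{theorem}\label{thm:parametric}
Given a connected simple graph with $n$ vertices and $m$ edges whose weights are linear functions of a parameter, we can compute all $K$ changes of its minimum spanning tree in $O((m+K)n^\eta)=O(mn^{1/3+\eta})$ time, for every fixed $\eta>0$.
\end{theorem}

This improves both previous bounds~\cite{fse,aegh} by a factor of nearly $n^{2/3}$. It also speeds up the bicriterion problems that are solved by evaluating all parametric trees, such as minimizing a quasiconcave function of two edge-weight sums (see~\cite{eppstein21}).

\paragraph{Moving Entities} During one time step the squared distances between the entities are quadratic polynomials. We apply Theorem~\ref{thm:main} to the complete graph on $\X$, with $s=2$ and $\eta/2$, and restart at every time $t_i$. This yields the arcs of Section~\ref{sec:represent}. Together with Theorem~\ref{thm:query} we obtain:

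\begin{theorem}\label{thm:entities}
Given $n$ entities in a space of fixed dimension, each with a trajectory of $\tau$ edges, we can compute all $K$ changes of their Euclidean minimum spanning tree in $O((\tau n^2+K)n^\eta)$ time, for every fixed $\eta>0$. After $O((\tau n+K)\log(\tau n))$ further preprocessing, we can report the Reeb graph $\RR_\eps$ with its components for any nondegenerate $\eps$ in $O(\Lambda_\eps\log(\tau n))$ time.
\end{theorem}

By Lemma~\ref{lem:lower}, the first bound is within a factor $n^\eta$ of the worst-case output size. It also holds for piecewise polynomial motion of bounded degree. For linear motion in the plane, Chan's bound~\cite{chan} of roughly $n^{25/9}$ changes per time step makes the running time subcubic in $n$. Any better bound on $K$ carries over directly.

For entities in general position in the plane, it suffices to give our structure the Delaunay edges. They contain the tree and can be maintained in $O(\log n)$ time per flip~\cite{agmr}. The working space is then $O(n^{1+\eta})$ and the time is $O((\tau n+\Phi+K)n^\eta)$, where $\Phi$ is the number of flips. So the quadratic term is not paid on inputs where the neighbours of an entity change rarely.

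\section{Concluding Remarks}

We showed that the minimum spanning tree of an arbitrary graph with moving weights can be maintained at a cost almost proportional to the size of the input and the number of changes. For trajectory data this gives a single compact structure from which the grouping structure can be extracted at any spatial scale.

Our bounds are amortized, and the constant $Q$ grows extremely fast as $\eta$ decreases. We have not implemented the algorithm, and do not expect it to be practical in its present form. It remains open whether polylogarithmic time per change is possible in general graphs. Our results also leave the worst-case value of $K$ open, but they show that this combinatorial question determines the time complexity of the parametric problem up to a factor $n^\eta$.

\end{document}
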